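# Multi-User MISO Interference Channels with Weak Interference: Optimality of Beamforming and the Capacity Region

Claude

*Autonomous unpublished manuscript*

**Abstract**

Shang, Chen and Poor proved that beamforming is optimal for the multiple-input single-output interference channel when the inputs are Gaussian and the receivers treat interference as noise. We remove both restrictions under sufficiently weak interference. For any number of users, an explicit open condition on the channel ensures that beamforming with single-user detection achieves the entire capacity region. As the cross links are scaled down, this conclusion holds if and only if every transmitter is able to zero-force. For two users we also solve the remaining case, in which beamforming must be combined with one layer of rate splitting. In particular, we obtain the full capacity region of the two-user scalar Gaussian interference channel for all sufficiently small cross gains.

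## I. Introduction

The capacity region of the two-user scalar Gaussian interference channel (IC) is known under strong interference [2], [3], and to within one bit in general [4]. Under weak interference, the established exact results concern special points. Single-user detection (SUD), which treats interference as noise, achieves the sum capacity in the noisy-interference regime [5]–[7]. The corner points were found in [8], [9].

For the one-sided channel, the Han–Kobayashi region with Gaussian inputs was evaluated in [10]. An inequality implying its optimality was conjectured in [11]. That inequality holds for the large weights that select a corner point [12], but fails in general [13]. General Gaussian-optimality claims appear in the preprints [14] and [15], the latter in a model that prescribes the signaling ensemble. We neither use nor verify those claims.

For the $m$-user multiple-input single-output (MISO) IC, Shang, Chen and Poor [1, Theorem 3] showed that beamforming attains the boundary of the region achievable with proper Gaussian inputs and SUD. Other proofs and parametrizations are in [16], [17]. These results do not bound the rates of other codes, and improper Gaussian inputs can already do better [18]. Converses against all codes are known for the two-user sum rate under noisy interference [19], [20], and for two users under generally strong interference [21]. Recently, [22] obtained the sum capacity of finite-alphabet $m$-user ICs close to an interference-free channel.

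In this paper we prove that beamforming is optimal among all codes, along the whole boundary, when interference is weak enough.

- Theorem 1 gives the capacity region of every two-user MISO IC with sufficiently weak cross links, including the scalar and one-sided channels.
- Theorem 2 gives an explicit condition under which the convex hull of the region of [1] is the capacity region, for any $m$.
- Theorem 3 identifies exactly which channels have this property once their cross links are scaled down.

The regions are exact at nonzero interference. The thresholds are small, however, and for the sum rate alone the earlier conditions can be less restrictive.

The main difficulty is that weights in a weighted sum rate can have arbitrarily large ratios. A small benefit from non-Gaussian interference at one receiver can then outweigh a large loss elsewhere. We handle this with a genie that depends on the codebook and reveals an optimal lossy description of each interfering codeword.

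Section II develops the tools and treats two users. Section III treats $m$ users. Section IV gives examples, and Section V concludes. We use the following notation.

- Logarithms are natural, $(\cdot)^\dagger$ is the conjugate transpose, and conv is the convex hull.
- $\|\cdot\|$ is the Euclidean or Frobenius norm, and $\|\mathbf X\|_{\mathbf K}^2=\operatorname{tr}(\mathbf X^\dagger\mathbf K\mathbf X)$.
- $\gamma_v$ is the law, or density, of $\mathcal{CN}(\mathbf 0,v\mathbf I)$ on $\mathbb C^n$. Newly introduced Gaussian noises are independent of all other variables unless stated otherwise.
- $D_v(V)$ is the relative entropy $D(P_V\|\gamma_v)$, and $d_v(V)$ is the minimum of $\mathbb E\|V-G\|^2$ over couplings with $G\sim\gamma_v$. Their averages over conditional laws are $D_v(V|U)$ and $d_v(V|U)$.
- $V$ is *$L$-sub-Gaussian* if $\mathbb E e^{2\operatorname{Re}\langle u,V\rangle}\le e^{L\|u\|^2}$ for all $u$.

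## II. Two-user MISO IC with weak interference

We state the model and the lemmas for general $m$, since Section III also needs them. Receiver $i$ observes

$$Y_i=\sum_{j=1}^m \boldsymbol h_{ji}^\dagger\boldsymbol x_j+Z_i,\qquad Z_i\sim\mathcal{CN}(0,1),$$

where $\boldsymbol x_j\in\mathbb C^{t_j}$ has average power at most $P_j$. Let $\mathcal C$ be the capacity region, and assume $p_j=P_j\|\boldsymbol h_{jj}\|^2>0$.

Let $\theta_j\in[0,\pi/2]$ be the angle between $\boldsymbol h_{jj}$ and the span of $\{\boldsymbol h_{ji}:i\ne j\}$, with $\theta_j=\pi/2$ if the span is trivial. Transmitter $j$ can zero-force and still reach its own receiver exactly when $\theta_j>0$.

For input covariances $\mathbf S_j$, put

$$a_i=\boldsymbol h_{ii}^\dagger\mathbf S_i\boldsymbol h_{ii},\quad \nu_i=1+\sum_{j\ne i}\boldsymbol h_{ji}^\dagger\mathbf S_j\boldsymbol h_{ji},\quad \sigma_i=a_i+\nu_i,\quad \beta_i=\frac1{\nu_i}-\frac1{\sigma_i}.\tag{1}$$

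The beamforming region $\mathcal B$ consists of the rates $0\le R_i\le\log(\sigma_i/\nu_i)$ obtained with $\mathbf S_j=\boldsymbol w_j\boldsymbol w_j^\dagger$ and $\|\boldsymbol w_j\|^2\le P_j$. It is achievable with SUD.

### A. Problem reformulation

A code of length $n$ gives independent, finitely supported $t_j\times n$ random matrices $\mathbf X_j$ with $\mathbb E\|\mathbf X_j\|^2\le nP_j$. From now on $Y_i$ and $Z_i$ denote blocks of length $n$. Write

$$A_j=\boldsymbol h_{jj}^\dagger\mathbf X_j,\qquad B_{ji}=\boldsymbol h_{ji}^\dagger\mathbf X_j,\qquad I_i=I(A_i;Y_i).$$

By Fano's inequality, a bound $\sum_i\mu_iI_i\le nM$ for all such inputs implies $\sum_i\mu_iR_i\le M$ on $\mathcal C$. We assume $\mathbb E\mathbf X_j=\mathbf 0$, because centering preserves each $I_i$ and does not increase power.

We use three standard facts. With $Z\sim\gamma_\tau$,

$$h(V)=n\log(\pi e v)+\frac{\mathbb E\|V\|^2-nv}{v}-D_v(V),\tag{2}$$

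$$d_v(V)\le vD_v(V),\tag{3}$$

$$D_{q+\tau}(V+Z)\le\frac q{q+\tau}D_q(V).\tag{4}$$

Here (3) is Talagrand's inequality [23], which was applied to ICs in [8]. Inequality (4) is entropy decay for the Ornstein–Uhlenbeck semigroup [24, Ch. 5].

The first lemma is a quantitative form of the eigenvector description of optimal beams in [1], [16], [17].

*Lemma 1:* Let $\mathbf G=\alpha\boldsymbol h\boldsymbol h^\dagger-\sum_i\kappa_i\boldsymbol g_i\boldsymbol g_i^\dagger$, with $\alpha>0$, $\kappa_i\ge0$ and $\boldsymbol h\ne\mathbf 0$. Suppose its largest eigenvalue satisfies $\lambda\ge y\alpha\|\boldsymbol h\|^2$ for some $y\in(0,1)$. Let $\mathbf S$ maximize $\operatorname{tr}(\mathbf{GS})$ subject to $\mathbf S\succeq\mathbf 0$ and $\operatorname{tr}\mathbf S\le P$, where $P>0$.

Then $\mathbf S=\boldsymbol w\boldsymbol w^\dagger$, $\|\boldsymbol w\|^2=P$ and $\operatorname{tr}(\mathbf{GS})=\lambda P$. The quantities $a=|\boldsymbol h^\dagger\boldsymbol w|^2$ and $c_i=\boldsymbol g_i^\dagger\boldsymbol w/\boldsymbol h^\dagger\boldsymbol w$ satisfy

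$$a\ge yP\|\boldsymbol h\|^2,\qquad \sum_i\kappa_i|c_i|^2\le(1-y)\alpha.\tag{5}$$

For any matrix $\mathbf X$, put $\mathbf X_\perp=\mathbf X-\boldsymbol w\boldsymbol h^\dagger\mathbf X/\boldsymbol h^\dagger\boldsymbol w$ and $\Delta_i=\boldsymbol g_i^\dagger\mathbf X_\perp=\boldsymbol g_i^\dagger\mathbf X-c_i\boldsymbol h^\dagger\mathbf X$. Then

$$\lambda\|\mathbf X\|^2-\operatorname{tr}(\mathbf X^\dagger\mathbf G\mathbf X)=\lambda\|\mathbf X_\perp\|^2+\sum_i\kappa_i\|\Delta_i\|^2.\tag{6}$$

*Proof:* The matrix $\lambda\mathbf I-\mathbf G\succeq\mathbf 0$ is a positive definite matrix minus a rank-one matrix, so its kernel is a line. A maximizer puts all its power on that line. The identity $\lambda P=a(\alpha-\sum_i\kappa_i|c_i|^2)$ and the bound $a\le P\|\boldsymbol h\|^2$ give (5). The left side of (6) is unchanged when $\mathbf X$ is replaced by $\mathbf X_\perp$, and $\boldsymbol h^\dagger\mathbf X_\perp=\mathbf 0$. ■

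The next lemma is the correlated-noise genie of [5]–[7], with the relative entropy terms retained.

*Lemma 2:* Let $A,B$ be independent, centered and finitely supported. Let $a\ge0$, $\nu\ge1$ and $\omega>\nu^2$. Put $\sigma=a+\nu$, $\beta=1/\nu-1/\sigma$ and $\tau=1-\nu^2/\omega$. For $Z\sim\gamma_1$, $W\sim\gamma_\omega$ and $Z'\sim\gamma_\tau$,

$$\begin{aligned}I(A;A+B+Z)\le{}& n\log\frac\sigma\nu+\frac{\mathbb E\|A\|^2-na}\sigma-\beta\big(\mathbb E\|B\|^2-n(\nu-1)\big)\\&-D_{a+\omega}(A+W)+D_{\nu-1+\tau}(B+Z').\end{aligned}$$

The proof is in Appendix A.

We now construct the codebook-dependent genie. Given a variable $U$, a hat denotes conditional expectation and a tilde denotes the remainder: $\hat{\mathbf X}=\mathbb E[\mathbf X|U]$ and $\tilde{\mathbf X}=\mathbf X-\hat{\mathbf X}$.

*Lemma 3:* Let $\mathbf X$ be centered and finitely supported, and let $\mathbf K\succ\mathbf 0$. The functional

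$$I(\mathbf X;U)+\mathbb E\|\tilde{\mathbf X}\|_{\mathbf K}^2\tag{7}$$

attains its minimum over finitely valued $U$. Every minimizer has the following properties.

1. $I(\mathbf X;U)\le\mathbb E\|\hat{\mathbf X}\|_{\mathbf K}^2$.
2. Given any value of $U$, the vector $\boldsymbol g^\dagger\tilde{\mathbf X}$ is $(\boldsymbol g^\dagger\mathbf K^{-1}\boldsymbol g)$-sub-Gaussian for every $\boldsymbol g$.

The proof is in Appendix B. The minimizer is a rate-distortion test channel. Its use here is in the spirit of the low-entropy decompositions of [25], [26].

Sub-Gaussianity makes the approach to a Gaussian law second order in the signal-to-noise ratio, whereas (4) is first order. A related improvement under a Poincaré inequality appears in [27].

*Lemma 4:* If $V$ is $L$-sub-Gaussian, $0\le q\le L/2$ and $Z\sim\gamma_\tau$, then

$$D_{q+\tau}(V+Z)\le\frac{8L}{\tau^2}\,d_q(V).$$

The proof is in Appendix C.

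The last tool bounds the part of the genie's information that a receiver could not have learned from the noisy interference itself.

*Lemma 5:* Let $B\in\mathbb C^n$ be centered and finitely supported, and let $U$ minimize $I(B;U)+k\mathbb E\|\tilde B\|^2$, where $k>0$. Let $N=B+Z$ with $Z\sim\gamma_1$, and let $1\le\nu<\sigma$. Define

$$Q(u|z)\propto P(u)\,\gamma_\sigma\big(z-\mathbb E[B|U=u]\big),$$

$$\Psi=\mathbb E\log\frac{P(U|N)}{Q(U|N)}\ge 0,\qquad \delta=D_\nu(\tilde B+Z|U).$$

Then

$$I(U;B)-I(U;N)\le(8+34k\nu)\Big(\frac\sigma{\sigma-\nu}\Big)^2(\Psi+\delta).$$

The proof is in Appendix D.

### B. Optimal solution for a transmitter that cannot zero-force

Let $m=2$ and $\theta_1=0$. Then $\boldsymbol h_{12}^\dagger=c\,\boldsymbol h_{11}^\dagger$ with $g=|c|^2>0$.

Consider the following special case of the Han–Kobayashi scheme [2]. Transmitter 1 beamforms along $\boldsymbol h_{11}$. It assigns received power $a_1\in[0,p_1]$ to a private message and $p_1-a_1$ to a common message. Transmitter 2 sends a private message with covariance $\mathbf S_2$. Apply (1) to the private signals, so that $\nu_2=1+ga_1$, and put $\bar\sigma=1+gp_1+a_2$. The rates are

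$$R_1=\log\frac{\sigma_1}{\nu_1}+\log\frac{\bar\sigma}{\sigma_2},\qquad R_2=\log\frac{\sigma_2}{\nu_2}.\tag{8}$$

Receiver 2 can first decode the common message, whose rate is $\log(\bar\sigma/\sigma_2)$. So can receiver 1 if $g\nu_1\le1$, because then $g/\sigma_2\le1/\sigma_1$. Hence (8) is achievable under weak enough interference.

Let $\mathcal R_1$ be the set of nonnegative pairs dominated by (8) for some $a_1$ and some $\mathbf S_2=\boldsymbol w_2\boldsymbol w_2^\dagger$ with $\|\boldsymbol w_2\|^2=P_2$. Define $\mathcal R_2$ symmetrically, and set $\mathcal R_j=\emptyset$ if $\theta_j>0$. Put

$$\varepsilon=\max\{P_1\|\boldsymbol h_{12}\|^2,\;P_2\|\boldsymbol h_{21}\|^2\}.$$

*Lemma 6:* For every $p_0>0$ there are $\mu_0\ge2$ and $\varepsilon_1>0$ with the following property. If $\theta_1=0$, $p_1,p_2\ge p_0$, $\varepsilon\le\varepsilon_1$ and $\mu\ge\mu_0$, then

$$\max_{\mathcal C}(R_1+\mu R_2)=\max_{\mathcal R_1}(R_1+\mu R_2).$$

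*Proof:* Implied constants depend only on $p_0$. We take $\varepsilon\le1/10$, so $\nu_i\le1.1$. Note that

$$g(4+p_1)=O(\varepsilon),\qquad (2+p_2)\|\boldsymbol h_{21}\|^2/\|\boldsymbol h_{22}\|^2=O(\varepsilon).\tag{9}$$

In particular, $\mathcal R_1$ is achievable for small $\varepsilon$. We prove the converse in four steps.

*Step 1: the Gaussian optimum.* Let $(a_1,\mathbf S_2)$ maximize $f=R_1+\mu R_2$ in (8), with no rank constraint, and call the maximum $f^*$. The derivatives of $f$ in $a_1$ and $\mathbf S_2$ at this point are

$$\eta=\frac1{\sigma_1}-\frac g{\nu_2}-(\mu-1)g\beta_2,\qquad \mathbf G=\alpha\boldsymbol h_{22}\boldsymbol h_{22}^\dagger-\beta_1\boldsymbol h_{21}\boldsymbol h_{21}^\dagger,$$

where $\alpha=1/\bar\sigma+(\mu-1)/\sigma_2\ge1/(2+p_2)$.

First-order optimality says that $\mathbf S_2$ maximizes $\operatorname{tr}(\mathbf{GS})$. By (9), for small $\varepsilon$ the largest eigenvalue of $\mathbf G$ satisfies

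$$\lambda\ge\alpha\|\boldsymbol h_{22}\|^2-\|\boldsymbol h_{21}\|^2\ge\tfrac12\alpha\|\boldsymbol h_{22}\|^2\ge2\|\boldsymbol h_{21}\|^2.\tag{10}$$

Lemma 1 gives $\mathbf S_2=\boldsymbol w_2\boldsymbol w_2^\dagger$ at full power, so $f^*$ is attained in $\mathcal R_1$. It also gives $a_2\ge p_0/2$. Hence $1/\beta_2$ and $\sigma_2/a_2$ are $O(1)$, and $c'=\boldsymbol h_{21}^\dagger\boldsymbol w_2/\boldsymbol h_{22}^\dagger\boldsymbol w_2$ satisfies $|c'|^2=O(\varepsilon)$.

We can therefore choose $C=C(p_0)$ so that, with $k=\mu/C$ and $\mu_0$ large,

$$(8+34k\nu_2)(\sigma_2/a_2)^2\le\mu-2.\tag{11}$$

*Step 2: four bounds.* Take any code. Let $B=cA_1$ and $N=B+Z_2$. Define $U,\Psi,\delta$ by Lemma 5 with parameters $k,\nu_2,\sigma_2$. Let $W\sim\gamma_4$, $\tau_i=1-\nu_i^2/4$ and $Z_i'\sim\gamma_{\tau_i}$. Put

$$x=\mathbb E\|\tilde A_1\|^2-na_1,\quad z=\mathbb E\|A_2\|^2-na_2,\quad z'=\mathbb E\|B_{21}\|^2-n(\nu_1-1).$$

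Also put $\delta'=D_{\nu_2-1+\tau_2}(\tilde B+Z_2'|U)$. Data processing gives $\delta\le\delta'$.

By (2),

$$h(N)=I(U;N)+n\log(\pi e\nu_2)+gx/\nu_2-\delta.\tag{12}$$

Since $I_2=h(Y_2)-h(N)$ and $\mathbb E\|Y_2\|^2\le n\bar\sigma+z$, we obtain

$$I_2\le n\log\frac{\bar\sigma}{\nu_2}+\frac z{\bar\sigma}-\frac{gx}{\nu_2}+\delta-I(U;N).\tag{13}$$

Next consider the density $\phi(v)=\mathbb E\,\gamma_{\sigma_2}(v-\hat B)$. The function $\log\phi(v)+\|v\|^2/\sigma_2$ is convex, and $A_2$ is centered and independent of $N$. Jensen's inequality gives

$$\begin{aligned}h(Y_2)&\le-\mathbb E\log\phi(N+A_2)\le-\mathbb E\log\phi(N)+\mathbb E\|A_2\|^2/\sigma_2\\&=n\log(\pi e\sigma_2)+(z+gx)/\sigma_2+I(U;N)-\Psi.\end{aligned}$$

The equality uses $\phi(N)=P(U)\gamma_{\sigma_2}(N-\hat B)/Q(U|N)$. Subtracting (12) gives

$$I_2\le n\log\frac{\sigma_2}{\nu_2}+\frac z{\sigma_2}-\beta_2gx+\delta-\Psi.\tag{14}$$

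Finally, $I_2\le I(A_2;Y_2|U)$ and $I_1\le I(U;B)+I(A_1;Y_1|U)$. Applying Lemma 2 conditionally on $U$, with $\omega=4$, yields

$$I_2\le n\log\frac{\sigma_2}{\nu_2}+\frac z{\sigma_2}-\beta_2gx+\delta'-D_{a_2+4}(A_2+W),\tag{15}$$

$$\begin{aligned}I_1\le{}&I(U;B)+n\log\frac{\sigma_1}{\nu_1}+\frac x{\sigma_1}-\beta_1z'\\&-D_{a_1+4}(\tilde A_1+W|U)+D_{\nu_1-1+\tau_1}(B_{21}+Z_1').\end{aligned}\tag{16}$$

Add (13), (15), (16) and $\mu-2$ times (14). Lemma 5 and (11) give $I(U;B)-I(U;N)\le(\mu-2)(\Psi+\delta)$. Thus $I_1+\mu I_2\le nf^*+\Gamma_1+\Gamma_2$, where

$$\begin{aligned}\Gamma_1&=\eta x-D_{a_1+4}(\tilde A_1+W|U)+2\mu\delta',\\ \Gamma_2&=\alpha z-\beta_1z'-D_{a_2+4}(A_2+W)+D_{\nu_1-1+\tau_1}(B_{21}+Z_1').\end{aligned}$$

*Step 3: $\Gamma_2\le0$.* Let $\Delta=B_{21}-c'A_2$. The power constraint, (6) and (10) give

$$\alpha z-\beta_1z'=\mathbb E\operatorname{tr}(\mathbf X_2^\dagger\mathbf G\mathbf X_2)-n\lambda P_2\le-2\,\mathbb E\|\Delta\|^2.$$

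The vector $B_{21}+Z_1'$ has the law of $c'(A_2+W)+(\Delta+Z'')$. Here $Z''$ has variance $\tau''=\tau_1-4|c'|^2$, which is at least $1/2$ for small $\varepsilon$. By data processing, the chain rule and convexity,

$$\begin{aligned}D_{\nu_1-1+\tau_1}(B_{21}+Z_1')&\le D_{a_2+4}(A_2+W)+D_{\tau''}(\Delta+Z''|A_2+W)\\&\le D_{a_2+4}(A_2+W)+2\,\mathbb E\|\Delta\|^2.\end{aligned}$$

Hence $\Gamma_2\le0$.

*Step 4: $\Gamma_1\le0$.* Put $d=d_{a_1+4}(\tilde A_1+W|U)$ and $\eta^-=\max\{-\eta,0\}$. If $\eta>0$, then $a_1=p_1$ and $x\le0$. If $\eta<0$, then $a_1=0$ and $x=\mathbb E\|\tilde A_1\|^2\ge d$. So $\eta x\le-\eta^-d$ in every case, and (3) gives

$$\Gamma_1\le-\Big(\eta^-+\frac1{a_1+4}\Big)d+2\mu\delta'.\tag{17}$$

The definition of $\eta$ and the bound $\sigma_1\ge(a_1+4)/4$ give

$$\mu g\le2(\mu-1)g\le\frac8{\beta_2}\Big(\eta^-+\frac1{a_1+4}\Big).\tag{18}$$

Let $q=g(a_1+4)=O(\varepsilon)$. Given $U$, the vector $\tilde B+Z_2'$ has the law of $c(\tilde A_1+W)$ plus Gaussian noise of variance $\tau_2-4g\ge1/2$. By Lemma 3, $c(\tilde A_1+W)$ is conditionally $(1/k+2q)$-sub-Gaussian. Lemma 4 gives

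$$\delta'\le32(1/k+2q)\,gd.$$

With (17) and (18), this proves $\Gamma_1\le0$ whenever $512(C/\mu+2q)\le\beta_2$. That inequality holds for large $\mu_0$ and small $\varepsilon_1$. ■

### C. The capacity region of a two-user MISO IC

*Theorem 1:* For every $p_0>0$ and $\theta_0\in(0,\pi/2]$ there is $\varepsilon_0>0$ with the following property. If $p_1,p_2\ge p_0$, each $\theta_j$ lies in $\{0\}\cup[\theta_0,\pi/2]$, and $\varepsilon\le\varepsilon_0$, then

$$\mathcal C=\operatorname{conv}(\mathcal B\cup\mathcal R_1\cup\mathcal R_2).$$

In particular, time sharing among beamforming schemes achieves the whole capacity region.

*Proof:* The right side is achievable, compact, convex and closed under decreasing rates. It therefore suffices to compare weighted sums with positive weights. By symmetry, take the weights $(1,\mu)$ with $\mu\ge1$.

If $\theta_1=0$ and $\mu\ge\mu_0$, apply Lemma 6.

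Otherwise we apply Lemma 7 of Section III, whose proof uses only Lemmas 1–4. Take $y_1=y_2=\min\{1/2,\sin^2\theta_0\}$. For small $\varepsilon_0$, user 2 satisfies (20). User 1 satisfies $\sin^2\theta_1\ge y_1$ if $\theta_1\ge\theta_0$, and satisfies (20) if $\mu<\mu_0$. Finally, $\xi_{ji}\le(1+1/p_0)\varepsilon/y_j$ and $\rho_i$ is bounded below, so (21) holds. ■

The maximizers in Lemmas 6 and 7 use full power. The scalar case therefore takes a simple form.

*Corollary 1:* Consider

$$Y_1=X_1+\sqrt{g_2}X_2+Z_1,\qquad Y_2=\sqrt{g_1}X_1+X_2+Z_2,$$

with $P_1,P_2\ge p_0$ and $g_1,g_2\ge0$. There is $\varepsilon_0(p_0)>0$ such that the following holds when $g_1P_1,g_2P_2\le\varepsilon_0$. The capacity region is the convex hull of the rectangles

$$\begin{aligned}0\le R_1&\le\log\Big(1+\frac a{1+g_2P_2}\Big)+\log\frac{1+P_2+g_1P_1}{1+P_2+g_1a},\\ 0\le R_2&\le\log\Big(1+\frac{P_2}{1+g_1a}\Big),\qquad 0\le a\le P_1,\end{aligned}\tag{19}$$

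together with the rectangles obtained by exchanging the users.

One use of this channel is two uses of the real channel with the same signal-to-noise ratios. The corollary thus holds for real channels with all rates halved.

## III. Multi-user MISO IC with weak interference

### A. Optimality of beamforming for an $m$-user MISO IC

We first fix the weights. When the first alternative below holds for every user, the hypotheses do not involve the weights at all.

*Lemma 7:* Let $\mu_j>0$ and $y_j\in(0,1)$. Suppose that each $j$ satisfies either $\sin^2\theta_j\ge y_j$ or

$$\Big(1+\sum_{l=1}^mP_l\|\boldsymbol h_{lj}\|^2\Big)\sum_{i\ne j}\mu_i\|\boldsymbol h_{ji}\|^2\le(1-y_j)\mu_j\|\boldsymbol h_{jj}\|^2.\tag{20}$$

Let $\boldsymbol\Pi_j$ be the orthogonal projection onto $\boldsymbol h_{jj}$, and define

$$\xi_{ji}=\frac{P_j+\|\boldsymbol h_{jj}\|^{-2}}{y_j}\max\big\{(1-y_j)\|\boldsymbol h_{ji}\|^2,\|\boldsymbol\Pi_j\boldsymbol h_{ji}\|^2\big\},\qquad \rho_i=\frac{y_i^2p_i}{2+y_i^2p_i}.$$

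If

$$\sum_{j\ne i}\xi_{ji}\le\rho_i^3/300\quad\text{for every }i,\tag{21}$$

then the maximum of $\sum_i\mu_iR_i$ over $\mathcal C$ is attained by full-power beamforming with SUD.

*Proof:* *Step 1: the Gaussian optimum.* Let $(\mathbf S_j)$ maximize $\sum_i\mu_i\log(\sigma_i/\nu_i)$, with value $f^*$. Put $\alpha_j=\mu_j/\sigma_j$. By first-order optimality, $\mathbf S_j$ maximizes $\operatorname{tr}(\mathbf G_j\mathbf S)$, where

$$\mathbf G_j=\alpha_j\boldsymbol h_{jj}\boldsymbol h_{jj}^\dagger-\sum_{i\ne j}\mu_i\beta_i\boldsymbol h_{ji}\boldsymbol h_{ji}^\dagger.$$

The largest eigenvalue of $\mathbf G_j$ satisfies $\lambda_j\ge y_j\alpha_j\|\boldsymbol h_{jj}\|^2$. Under the first alternative, test with the component of $\boldsymbol h_{jj}$ orthogonal to the cross vectors. Under (20), test with $\boldsymbol h_{jj}$ and use $\beta_i\le1$.

Lemma 1 now provides full-power beams $\boldsymbol w_j$, coefficients $c_{ji}$, and the bound $a_j\ge y_jp_j$.

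*Step 2: parameters.* Define

$$r_j=y_j/2,\quad s_j=(1+r_j)(1+a_j),\quad \omega_j=s_j-a_j,\quad q_{ji}=|c_{ji}|^2s_j,$$

$$\mathbf K_j=\frac{\|\boldsymbol h_{jj}\|^2}{(1+r_j)s_j}\Big[\frac{y_j}{1-y_j}(\mathbf I-\boldsymbol\Pi_j)+r_j\boldsymbol\Pi_j\Big],\qquad \ell_{ji}=\boldsymbol h_{ji}^\dagger\mathbf K_j^{-1}\boldsymbol h_{ji}.$$

Inverting $\mathbf K_j$ gives $\ell_{ji}\le3(1+r_j)^2\xi_{ji}\le7\xi_{ji}$.

Since $p_j-a_j\le a_j(1-y_j)/y_j$, we have $\boldsymbol w_j^\dagger\mathbf K_j\boldsymbol w_j\le a_j/s_j$. Cauchy–Schwarz then gives $|c_{ji}|^2a_j\le\ell_{ji}a_j/s_j$, that is, $q_{ji}\le\ell_{ji}$.

Write $b_i=\nu_i-1$, $q_i=\sum_{j\ne i}q_{ji}$ and $\ell_i=\sum_{j\ne i}\ell_{ji}$. By (21),

$$b_i\le q_i\le\ell_i\le\rho_i^3/42.$$

Put $\tau_i=1-\nu_i^2/\omega_i$ and $\tau_i^0=\tau_i-(q_i-b_i)$. Because $\omega_i\ge1+y_i^2p_i/2=1/(1-\rho_i)$,

$$\tau_i\ge\tau_i^0\ge\rho_i-b_i-b_i^2-q_i\ge\tfrac{13}{14}\rho_i.$$

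Also $\beta_i\ge a_i/((1+a_i)\nu_i^2)\ge\frac{13}{14}\rho_i$. Since $32/42<(13/14)^3$, these bounds imply

$$32\,\ell_i/(\tau_i^0)^2\le\beta_i.\tag{22}$$

*Step 3: the genies.* Take any code. Independently for each $j$, let $U_j$ be given by Lemma 3 for $(\mathbf X_j,\mathbf K_j)$. Hats and tildes on the signals of user $j$ refer to $U_j$.

Let $U_{-i}=(U_j)_{j\ne i}$. It is independent of $A_i$, so $I_i\le I(A_i;Y_i|U_{-i})$. Apply Lemma 2 conditionally, with $W_i\sim\gamma_{\omega_i}$ and $Z_i'\sim\gamma_{\tau_i}$. Summing and grouping by transmitter gives

$$\sum_i\mu_iI_i\le nf^*+\sum_j\Gamma_j+\sum_i\mu_i\delta_i,\tag{23}$$

where

$$\begin{aligned}\Gamma_j&=\alpha_j\mathbb E\|A_j\|^2-\sum_{i\ne j}\mu_i\beta_i\mathbb E\|\tilde B_{ji}\|^2-n\lambda_jP_j-\mu_jD_{s_j}(A_j+W_j),\\ \delta_i&=D_{b_i+\tau_i}\Big(\sum_{j\ne i}\tilde B_{ji}+Z_i'\,\Big|\,U_{-i}\Big).\end{aligned}$$

We compare both sums in (23) with the quantities

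$$e_{ji}=\mathbb E\|\Delta_{ji}\|^2+q_{ji}H_j,$$

where $\Delta_{ji}=\tilde B_{ji}-c_{ji}\tilde A_j$ and $H_j=D_{s_j}(\tilde A_j+W_j|U_j)$.

*Step 4: the transmitter terms.* We drop the index $j$ where it is clear, and write $\boldsymbol h=\boldsymbol h_{jj}$. The chain rule and Lemma 3 give

$$D_s(A+W)=D_s(A+W|U)-I(A+W;U)\ge H+\frac{\mathbb E\|\hat A\|^2}s-\mathbb E\|\hat{\mathbf X}\|_{\mathbf K}^2.\tag{24}$$

Let $t=\alpha s(1-y)(1+r)$. Then $t\le\mu_j(1-y)(1+y/2)^2\le\mu_j$, and

$$t\big(\mathbf K-\boldsymbol h\boldsymbol h^\dagger/s\big)=\alpha y\|\boldsymbol h\|^2\mathbf I-\alpha\boldsymbol h\boldsymbol h^\dagger\preceq\lambda\mathbf I-\alpha\boldsymbol h\boldsymbol h^\dagger.\tag{25}$$

In $\Gamma_j$, lower the coefficient of $D_s(A+W)\ge0$ from $\mu_j$ to $t$ and apply (24). Also use

$$nP\ge\mathbb E\|\hat{\mathbf X}\|^2+\mathbb E\|\tilde{\mathbf X}\|^2,\qquad \mathbb E\|A\|^2=\mathbb E\|\hat A\|^2+\mathbb E\|\tilde A\|^2.$$

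By (25), the terms involving $\hat{\mathbf X}$ have a nonpositive sum. Hence

$$\Gamma_j\le\mathbb E\operatorname{tr}(\tilde{\mathbf X}^\dagger\mathbf G\tilde{\mathbf X})-\lambda\mathbb E\|\tilde{\mathbf X}\|^2-tH.$$

By (5), $t\ge(1-y)\alpha s\ge\sum_{i\ne j}\mu_i\beta_iq_{ji}$. Together with (6), this gives

$$\Gamma_j\le-\sum_{i\ne j}\mu_i\beta_ie_{ji}.\tag{26}$$

*Step 5: the receiver terms.* Put

$$V_{ji}=\tilde B_{ji}+c_{ji}W_j=\Delta_{ji}+c_{ji}(\tilde A_j+W_j),\qquad V_i=\sum_{j\ne i}V_{ji}.$$

Given $U_{-i}$, the summands are independent and centered. By Lemma 3 and $|c_{ji}|^2\omega_j\le\ell_{ji}$, each is $2\ell_{ji}$-sub-Gaussian. So $V_i$ is conditionally $2\ell_i$-sub-Gaussian.

The triangle inequality and (3) give $d_{q_{ji}}(V_{ji}|U_j)\le2e_{ji}$. Couple the summands independently. The coupling errors are centered, so

$$d_{q_i}(V_i|U_{-i})\le2\sum_{j\ne i}e_{ji}.$$

Since $\sum_{j\ne i}|c_{ji}|^2\omega_j=q_i-b_i$, the vector defining $\delta_i$ has the conditional law of $V_i$ plus Gaussian noise of variance $\tau_i^0$. Lemma 4 and (22) yield

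$$\delta_i\le\frac{32\,\ell_i}{(\tau_i^0)^2}\sum_{j\ne i}e_{ji}\le\beta_i\sum_{j\ne i}e_{ji}.$$

Substituting this and (26) into (23) gives $\sum_i\mu_iI_i\le nf^*$. ■

### B. The capacity region of $m$-user MISO ICs

*Theorem 2:* Suppose that $\theta_j>0$ for all $j$, and that for every $i$,

$$\sum_{j\ne i}\Big(P_j+\frac1{\|\boldsymbol h_{jj}\|^2}\Big)\|\boldsymbol h_{ji}\|^2\cot^2\theta_j<\frac1{300}\left(\frac{p_i\sin^4\theta_i}{2+p_i\sin^4\theta_i}\right)^3.\tag{27}$$

Then $\mathcal C=\operatorname{conv}\mathcal B$. That is, beamforming, SUD and time sharing achieve the entire capacity region.

*Proof:* Take $y_j=\sin^2\theta_j$. Since $\|\boldsymbol\Pi_j\boldsymbol h_{ji}\|\le\|\boldsymbol h_{ji}\|\cos\theta_j$, condition (27) implies (21). If some $\theta_j=\pi/2$, take $y_j$ slightly below 1 instead, which the strict inequality permits. Lemma 7 then applies to every positive weight vector, and these weights determine $\operatorname{conv}\mathcal B$. ■

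The assumption $\theta_j>0$ holds for almost all channel vectors when $t_j\ge m$. The next theorem shows that it cannot be dropped.

*Theorem 3:* Fix an $m$-user MISO IC and multiply all its cross vectors by $\epsilon>0$. For all sufficiently small $\epsilon$,

$$\mathcal C=\operatorname{conv}\mathcal B\quad\Longleftrightarrow\quad\theta_j>0\text{ for every }j.$$

*Proof:* Scaling preserves the angles. If they are all positive, (27) holds for small $\epsilon$.

Suppose instead that $\theta_1=0$. Let $F$ be the maximum of $\sum_{i\ne1}R_i$ over $\mathcal B$. As $\epsilon\to0$, $F$ tends to $\sum_{i\ne1}\log(1+p_i)$. For small $\epsilon$, every maximizer therefore has $a_i>0$ for all $i\ne1$.

At a maximizer, $\boldsymbol w_1$ must be orthogonal to all cross vectors of user 1, since otherwise silencing that user would increase the sum. As $\theta_1=0$, it is also orthogonal to $\boldsymbol h_{11}$. Thus every point of $\operatorname{conv}\mathcal B$ with $\sum_{i\ne1}R_i=F$ has $R_1=0$.

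Now keep the other users at a maximizer, and let user 1 transmit along $\boldsymbol h_{11}$. Choose its rate positive but small enough that every receiver it reaches can decode and subtract it first. The other rates are unchanged, so this achievable point lies outside $\operatorname{conv}\mathcal B$. ■

## IV. Numerical examples

Consider two users with $P_1=P_2=P$ and

$$\boldsymbol h_{11}=\boldsymbol h_{22}=[1,0]^T,\qquad \boldsymbol h_{12}=\boldsymbol h_{21}=\sqrt g\,[\cos\theta,\sin\theta]^T.$$

*Example 1:* Take $P=6$ and $\theta=\pi/3$, as in [1, Fig. 4]. Condition (27) holds for $g\le3.5\times10^{-4}$. The capacity region is then the convex hull of the closed-form region of [1, Theorem 1]. Its corner points are approximately $(1.95,1.70)$ and $(1.70,1.95)$ nats, and Theorem 2 covers the whole boundary between them.

*Example 2:* Take $P=10$, $g=1$ and $\theta=89.3^\circ$. The two sides of (27) are approximately $1.64\times10^{-3}$ and $1.93\times10^{-3}$. So the theorem also covers cross vectors as long as the direct ones, provided they are nearly orthogonal to them.

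## V. Conclusion

Under sufficiently weak interference, the optimality of beamforming extends from Gaussian inputs with SUD to arbitrary codes and receivers. For any number of users, SUD then achieves the whole capacity region exactly when all transmitters can zero-force. For two users, one common layer suffices in every other case.

We have not optimized the constants. Our results leave open moderate interference, and the full region for three or more users when some transmitter cannot zero-force.

## Appendix

### A. Proof of Lemma 2

Realize $Z=(\nu/\omega)W+Z'$. Put $Y=A+B+Z$, $T=A+W$ and $k=\sigma/(a+\omega)$. Then

$$I(A;Y)\le I(A;T,Y)\le h(T)-h(W)+h(Y-kT)-h(B+Z').$$

Let $x_A=\mathbb E\|A\|^2-na$ and $x_B=\mathbb E\|B\|^2-n(\nu-1)$. Let

$$v_1=\frac{\sigma(\omega-\nu)}{a+\omega},\qquad v_2=\nu-1+\tau=\frac{\nu(\omega-\nu)}\omega.$$

The second moments of $T$, $Y-kT$ and $B+Z'$ are, respectively,

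$$n(a+\omega)+x_A,\qquad nv_1+(1-k)^2x_A+x_B,\qquad nv_2+x_B.$$

Apply (2) to these three vectors, and discard $-D_{v_1}(Y-kT)\le0$. The lemma follows from the identities

$$\frac{(a+\omega)v_1}{\omega v_2}=\frac\sigma\nu,\qquad \frac1{a+\omega}+\frac{(1-k)^2}{v_1}=\frac1\sigma,\qquad \frac1{v_1}-\frac1{v_2}=-\beta.\qquad\blacksquare$$

### B. Proof of Lemma 3

The functional (7) equals the entropy of $\mathbf X$ plus the average of a continuous function of $P_{\mathbf X|U=u}$. These laws lie in a finite-dimensional simplex and average to $P_{\mathbf X}$. Carathéodory's theorem and compactness give a finitely valued minimizer. Comparing it with a constant $U$ proves property 1.

For property 2, fix $u$ and write $P_u=P_{\mathbf X|U=u}$. Let $Q\ll P_u$. For small $\epsilon>0$ we can write $P_u=\epsilon Q+(1-\epsilon)Q_\epsilon$, with $D(Q_\epsilon\|P_u)=O(\epsilon^2)$.

Split $u$ into two values according to this mixture. The mutual information increases by $P(u)[\epsilon D(Q\|P_u)+O(\epsilon^2)]$. The distortion decreases by at least $P(u)\epsilon\|\mathbb E_Q\tilde{\mathbf X}\|_{\mathbf K}^2$. Minimality therefore gives

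$$\|\mathbb E_Q\tilde{\mathbf X}\|_{\mathbf K}^2\le D(Q\|P_u).$$

As in [28], we dualize with the Gibbs variational formula. For every matrix $\boldsymbol\Theta$,

$$\log\mathbb E_{P_u}e^{2\operatorname{Re}\langle\boldsymbol\Theta,\tilde{\mathbf X}\rangle}=\max_Q\Big\{2\operatorname{Re}\langle\boldsymbol\Theta,\mathbb E_Q\tilde{\mathbf X}\rangle-D(Q\|P_u)\Big\}\le\|\boldsymbol\Theta\|_{\mathbf K^{-1}}^2.$$

Taking $\boldsymbol\Theta$ to be $\boldsymbol g$ times an arbitrary row vector proves property 2. ■

### C. Proof of Lemma 4

Couple $V$ optimally with $G\sim\gamma_q$. Put $F=V-G$ and $d=\mathbb E\|F\|^2=d_q(V)$. Hölder's inequality with exponents $3/2$ and $3$ shows that $F$ is sub-Gaussian with constant $3L/2+3q\le3L$.

Split $Z=Z_1+Z_2$ into independent parts of variances $\tau_1=\tau/4$ and $\tau_2=3\tau/4$. Put $T_1=G+Z_1$ and $T_2=F+Z_2$. Since $T_1\sim\gamma_{q+\tau_1}$, data processing gives

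$$D_{q+\tau}(V+Z)\le D(P_{T_1T_2}\|\gamma_{q+\tau_1}\otimes\gamma_{\tau_2})=I(T_1;T_2)+D_{\tau_2}(T_2).$$

Apply (4) to the conditional laws of $G$ given $T_2$. This gives

$$I(T_1;T_2)\le\frac q{\tau_1}I(G;T_2)\le\frac q{\tau_1}I(F;T_2)\le\frac{qd}{\tau_1\tau_2}\le\frac{8Ld}{3\tau^2}.$$

For the second term, let $F'$ be an independent copy of $F$. Jensen's inequality in $Z_2$ gives

$$\begin{aligned}D_{\tau_2}(T_2)&=\mathbb E\log\mathbb E_{F'}\exp\frac{2\operatorname{Re}\langle F',F+Z_2\rangle-\|F'\|^2}{\tau_2}\\&\le\mathbb E\log\mathbb E_{F'}\exp\frac{2\operatorname{Re}\langle F',F\rangle}{\tau_2}\le\frac{3Ld}{\tau_2^2}=\frac{16Ld}{3\tau^2}.\end{aligned}$$

Adding the two bounds proves the lemma. ■

### D. Proof of Lemma 5

The derivative formulas below are variants of the matched and mismatched estimation identities of [29], [30]. Bayesian estimation is also compared with rate-distortion functionals, for a different purpose, in [31].

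Divide all vectors by $\sqrt\sigma$, keeping their names. The noise variance becomes $\tau=1/\sigma$, the reference variance becomes $v=\nu/\sigma\in[\tau,1)$, and the distortion weight becomes $k'=k\sigma$. The quantities $\Psi$ and $\delta$ are unchanged.

For $s\in[0,v]$ and $W\sim\gamma_1$, define

$$\tilde N_s=\tilde B+Z+\sqrt s\,W,\qquad N_s=(1+s)\hat B+\tilde N_s.$$

Thus $N_0=N$. Let $P_s(u|z)$ be the posterior of $U$ given $N_s=z$. With $\hat b_u=\mathbb E[B|U=u]$, put

$$Q_s(u|z)\propto P(u)\exp\big(2\operatorname{Re}\langle\hat b_u,z\rangle-(1+s)\|\hat b_u\|^2\big).$$

Then $\Psi_s=\mathbb E\log[P_s(U|N_s)/Q_s(U|N_s)]$ is nonnegative, and $\Psi_0=\Psi$.

Write $\nabla=\partial/\partial\bar z$ and $\mathcal L=\sum_l\partial^2/\partial z_l\partial\bar z_l$. Let $\chi$ be the score $\nabla\log p_{N_s|U}$, evaluated at $(N_s,U)$. Define

$$e=\hat B-\mathbb E[\hat B|N_s],\qquad \zeta=\chi-\mathbb E[\chi|N_s],\qquad r=\chi+\frac{\tilde N_s}{v+s}.$$

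Note that $\zeta=\nabla\log P_s(U|N_s)$. Put $m_s=\mathbb E\|e\|^2$ and $J_s=\mathbb E\|r\|^2$. De Bruijn's identity reads $\frac d{ds}D_{v+s}(\tilde N_s|U)=-J_s$, so

$$\int_0^vJ_s\,ds\le\delta.\tag{28}$$

*Step 1: a bound on the estimation error.* For the functions used below,

$$\frac d{ds}\mathbb E\varphi_s(U,N_s)=\mathbb E\big[\partial_s\varphi_s+2\operatorname{Re}\langle\hat B,\nabla\varphi_s\rangle+\mathcal L\varphi_s\big].$$

All densities are finite Gaussian mixtures with variance at least $\tau$. This justifies differentiation under the integral and integration by parts.

For $\varphi_s=\log P_s$, the first term has mean zero because $\sum_uP_s(u|z)=1$. The second has mean $2\operatorname{Re}\mathbb E\langle e,\zeta\rangle$. By integration by parts, the third has mean $-\operatorname{Re}\mathbb E\langle\chi,\zeta\rangle=-\mathbb E\|\zeta\|^2$. Hence

$$\frac d{ds}I(U;N_s)=\frac d{ds}\mathbb E\log P_s(U|N_s)=m_s-\mathbb E\|\zeta-e\|^2.\tag{29}$$

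For $\varphi_s=\log Q_s$, let $\bar b$ and $\bar m$ be the means of $\hat b_u$ and $\|\hat b_u\|^2$ under $Q_s(\cdot|N_s)$. The three terms are

$$\bar m-\|\hat B\|^2,\qquad 2\operatorname{Re}\langle\hat B,\hat B-\bar b\rangle,\qquad \|\bar b\|^2-\bar m.$$

Their sum is $\|\hat B-\bar b\|^2$, whose mean is at least $m_s$. Therefore $\Psi_s'\le-\mathbb E\|\zeta-e\|^2$, and

$$\int_0^v\mathbb E\|\zeta-e\|^2ds\le\Psi.\tag{30}$$

Since $\tilde N_s-\mathbb E[\tilde N_s|N_s]=-(1+s)e$, we have

$$\zeta-e=\frac{1-v}{v+s}\,e+r-\mathbb E[r|N_s].$$

For $s\le v$, it follows that $(1-v)^2m_s/(4v^2)\le2\mathbb E\|\zeta-e\|^2+2J_s$. By (28) and (30),

$$M:=\int_0^vm_s\,ds\le\frac{8v^2}{(1-v)^2}(\Psi+\delta).\tag{31}$$

*Step 2: a competing description.* Fix $s$. Draw $V$ from the conditional law of $\hat B$ given $N_s$, conditionally independently of everything else. Data processing and (29) give

$$I(B;V)\le I(N_s;V)=I(N_s;\hat B)\le I(U;N_s)\le I(U;N)+M.$$

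Its distortion is

$$\mathbb E\|B-V\|^2=\mathbb E\|\tilde B\|^2+2m_s+2\operatorname{Re}\mathbb E\langle\tilde B,e\rangle.$$

To bound the last term, use Tweedie's formula for the posterior mean in Gaussian noise:

$$\mathbb E[\tilde B|U,N_s]=\tilde N_s+(\tau+s)\chi=\frac{v-\tau}{v+s}\tilde N_s+(\tau+s)r.$$

The vector $e$ is a function of $(U,N_s)$, and $\mathbb E\langle\tilde N_s,e\rangle=-(1+s)m_s\le0$. Thus

$$\operatorname{Re}\mathbb E\langle\tilde B,e\rangle\le2v\sqrt{m_sJ_s}\le m_s+v^2J_s.$$

The variable $V$ is finitely valued, so the minimality of $U$ gives

$$I(B;U)+k'\mathbb E\|\tilde B\|^2\le I(B;V)+k'\mathbb E\|B-V\|^2.$$

Combining these bounds,

$$I(U;B)-I(U;N)\le M+k'(4m_s+2v^2J_s).$$

Average over $s\in[0,v]$ and apply (28) and (31). Since $k'v=k\nu$,

$$I(U;B)-I(U;N)\le M+\frac{4k'M}v+2k'v\delta\le\frac{8+34k\nu}{(1-v)^2}(\Psi+\delta).\qquad\blacksquare$$
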